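\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{corr}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[defn]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Uniform counting and sets of perfect powers]{Uniform counting near exponential hypersurfaces and sets of perfect powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective counting theorem for rational points very close to the graph of the exponential of an affine function, with a bound independent of the coefficients. We deduce that a subset of $\{1,\ldots,N\}$ in which $ab+1$ is a perfect power for all distinct $a,b$ has $O((\log\log N)^{15})$ elements, and that the interval $[N,N+\sqrt N]$ contains $O(\log\log N)$ perfect powers.
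\end{abstract}
\keywords{Perfect powers, Diophantine tuples, rational points, Pfaffian functions, effectivity}
\subjclass[2020]{11D61 (Primary), 11J86, 11B30 (Secondary)}
\maketitle

\section{Introduction}
\label{sec:intro}

Suppose that $\cS$ is a set of positive integers such that $ab+1$ is a perfect power whenever $a$ and $b$ are distinct elements of $\cS$. (A \emph{perfect power} is a number $x^k$ with integers $x,k\geq2$.) If all of these powers are squares, then $\cS$ is a Diophantine tuple, and Dujella \cite{Duj} showed that it has at most five elements. If the exponent may vary with the pair, then no absolute bound is known, although Luca \cite{Luc} deduced one from the $abc$ conjecture. The unconditional results assume that $\cS\subseteq\{1,\ldots,N\}$ and bound $\#\cS$ in terms of $N$. The first, of order $(\log N)^2/\log\log N$, is due to Gyarmati, S\'ark\"ozy and Stewart \cite{GSS}. After improvements by Bugeaud and Gyarmati \cite{BG}, Luca \cite{Luc}, and Gyarmati and Stewart \cite{GS}, the best bound known to us is Stewart's \cite{Ste1},
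\[
\#\cS\ll(\log N)^{2/3}(\log\log N)^{1/3}.
\]
For related work, including other shifts, see \cite{DEGS} and \cite{CY}.

An older question of the same kind asks how many perfect powers can lie in $[N,N+\sqrt N]$. Again the $abc$ conjecture gives an absolute bound. Turk \cite{Tur} proved that there are $O(\sqrt{\log N})$. Loxton \cite{Lox}, with an argument completed by Bernstein \cite{Ber}, obtained
\[
\exp\left(40\sqrt{\log\log N\,\log\log\log N}\right),
\]
and Stewart \cite{Ste2} replaced $40$ by $30$. We know of no later improvement.

In this paper we bring both bounds down to a power of $\log\log N$. Slightly more precise statements are given in Sections \ref{sec:intervals} and \ref{sec:products}; the following two theorems are consequences of them.

\begin{theorem}\label{thm:introproducts}
Let $N\geq16$. Suppose that $\cS\subseteq\{1,\ldots,N\}$ and that $ab+1$ is a perfect power for all distinct $a,b\in\cS$. Then $\#\cS\leq c(\log\log N)^{15}$, where $c$ is an effectively computable absolute constant.
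\end{theorem}

\begin{theorem}\label{thm:introintervals}
Let $N\geq16$. The interval $[N,N+\sqrt N]$ contains at most $c\log\log N$ perfect powers, where $c$ is an effectively computable absolute constant.
\end{theorem}

We do not prove the absolute bounds predicted by the $abc$ conjecture, and these remain open. We do settle the order of magnitude in a version of the second question for longer intervals. If $(\log N)^\epsilon\leq K\leq(\log N)^{1-\epsilon}$, then the number of primes $k$ for which $[N,N+N^{1-1/K}]$ contains a $k$th power has exact order $K/\log K$ (Corollary \ref{cor:sharp}).

Our starting point is an idea of Jones and Thomas \cite{JT}. They proved a form of the Pila--Wilkie Theorem \cite{PW} for Pfaffian surfaces in which the constant depends only on the complexity of the defining equations, and not on their coefficients or on the domain to which the functions are restricted. This allows the restricted problem to be chosen after the height has been fixed, and the unrestricted result follows. We use uniformity of this kind for the Pfaffian hypersurfaces
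\[
y=\exp(\lambda(w)),\qquad \lambda\colon\R^n\to\R\text{ affine}.
\]
In our applications the whole hypersurface is chosen after the height. The coefficients of $\lambda$ are the number $\log N$, or the logarithms of elements of the unknown set $\cS$, so a constant which depended on them in an unspecified way would be of no use. Uniformity is also what permits our induction on $n$, in the course of which $\lambda$ changes in a way that we do not control.

We cannot simply quote \cite{JT}, or the polylogarithmic bounds of Binyamini, Novikov and Zak \cite{BNZ}. Our points lie only near the hypersurface, as in Habegger's work \cite{Hab}. Moreover, $w$ has much smaller height than $y$, and we need to know the dependence on $n$. We therefore prove the counting theorem that we need (Theorem \ref{thm:unres}) from the beginning. Its tools are familiar from Schneider's method in transcendence theory. We use a determinant as in Bombieri and Pila \cite{BP} and Laurent, Mignotte and Nesterenko \cite{LMN}, together with Waldschmidt's observation that one gains from the exponential involving only one linear form \cite[Chapter 7]{Wal}. Our zero estimate is of the type introduced by Masser \cite{Mas} and Philippon \cite{Phi}.

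To see how counting applies, suppose that $x^k$ is close to $N$. Then $\langle1/k,x\rangle$ is close to the curve $y=N^w$. This curve is a group, so $s$ such powers with different prime exponents give $2^s$ rational points close to it. The counting theorem allows only a power of $\log N$ such points, and hence $s\ll\log\log N$. The idea of using many powers simultaneously is Loxton's. He used a general lower bound for simultaneous linear forms in logarithms, whose constant grows very quickly with the number of logarithms. In our counting theorem the corresponding loss is polynomial. For Theorem \ref{thm:introproducts} we work in dimension about $\log\log N$, and we need many of the numbers $ab+1$ to be multiplicatively independent. We obtain this from the larger sieve and a sampling argument (Lemma \ref{lem:sieve}).

Section \ref{sec:prelims} contains definitions and the two outside results that we quote. Section \ref{sec:lemmas} contains the zero estimates. In Section \ref{sec:counting} we prove the counting theorem, first in a restricted form and then in general. The two applications follow in Sections \ref{sec:intervals} and \ref{sec:products}.

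\section{Preliminaries on heights and exponential hypersurfaces}
\label{sec:prelims}

Implied constants are effectively computable, and they are absolute unless a subscript indicates otherwise. The same applies to the meaning of `sufficiently large'.

Given $w\in\Q^n$, write $w=\langle p_1/q,\ldots,p_n/q\rangle$ with integers $p_i$ and $q\geq1$, where $q$ is as small as possible. We call $q$ the \emph{denominator} of $w$, and put $h(w)=\log\max\{q,|p_1|,\ldots,|p_n|\}$. We collect the properties of $h$ that we need.

\begin{lemma}\label{lem:heights}
Let $y,y'$ be positive rational numbers.
\begin{enumerate}[(i)]
\item We have $|\log y|\leq h(y)=h(1/y)$ and $h(yy')\leq h(y)+h(y')$.
\item If $y\neq y'$, then $|\log y-\log y'|\geq e^{-h(y)-h(y')}$.
\item Deleting coordinates of a point of $\Q^n$ does not increase its height.
\item If $w_0,\ldots,w_{n+1}\in\Q^n$ have height at most $A$, then
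\[
h\big(w_1+\cdots+w_{n+1}-(n+1)w_0\big)\leq(n+2)A+\log(2n+2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (iii) are immediate. For (ii), suppose that $y>y'$ and write $y/y'=p/q$ in lowest terms. Then $\log(p/q)\geq(p-q)/p\geq1/p$, and we apply (i). For (iv), use the product of the $n+2$ denominators as a common denominator.
\end{proof}

The points that we count are the following.

\begin{defn}\label{def:XY}
Let $\lambda\colon\R^n\to\R$ be an affine function and let $A,B,U$ be real numbers. We write $X(\lambda;A,B,U)$ for the set of $\langle w,y\rangle\in\Q^n\times\Q_{>0}$ such that
\[
h(w)\leq A,\qquad h(y)\leq B,\qquad|\log y-\lambda(w)|\leq e^{-U}.
\]
We write $Y(\lambda;A,B,U)$ for its projection to the last coordinate.
\end{defn}

The function $\exp\circ\lambda$ is Pfaffian, with a complexity that depends only on $n$. Its graph contains affine subspaces on which $y$ is constant, and these may carry many rational points. This is why we count the values of $y$.

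\begin{defn}\label{def:adm}
Let $U_0$ be a sufficiently large absolute constant, to be fixed in the proof of Proposition \ref{prop:interp}. Given a positive integer $n$, we say that $\langle n,A,B,U\rangle$ is \emph{admissible} if $U\geq U_0$, $A\geq\log U$, $B\geq0$ and
\[
n^3A\leq U^{1/3},\qquad n^3AB\leq10^{-5}\,U\log U.
\]
\end{defn}

Admissibility implies that $B\leq10^{-5}U$ and $n\leq U^{1/9}$. It is preserved if $n$ is replaced by a smaller positive integer.

We shall use the following standard form of B\'ezout's theorem (see \cite[Example 12.3.1]{Ful}).

\begin{theorem}\label{thm:bezout}
Let $\delta\geq1$. The common zero set in $\C^n$ of any family of polynomials of degree at most $\delta$ has at most $\delta^n$ irreducible components.
\end{theorem}

If such a zero set has dimension $d$, then it has at most $\delta^{n-d}$ components of dimension $d$. To see this, apply the theorem in a generic affine subspace of codimension $d$.

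Finally, in Section \ref{sec:products} we need the result on squares mentioned in the introduction.

\begin{theorem}[\cite{Duj}]\label{thm:dujella}
There is no set of six positive integers such that $ab+1$ is a square for all distinct $a,b$ in the set.
\end{theorem}

\section{Zero lemmas}
\label{sec:lemmas}

We regard $\Q^n\times\Q_{>0}$ as a group, in which the sum of $\langle w,y\rangle$ and $\langle w',y'\rangle$ is $\langle w+w',yy'\rangle$. If $\Sigma$ is a subset of this group or of $\Q^n$, then $\Sigma[k]$ denotes the set of sums of $k$ elements of $\Sigma$, with repetition allowed. The set $\Sigma[0]$ consists of the identity.

Both lemmas of this section are essentially known (see \cite[Chapter 5]{Wal}), and we include their short proofs. The first concerns the additive group.

\begin{lemma}\label{lem:additive}
Let $n,\delta$ be positive integers and let $S\subseteq\Q^n$ be a finite set containing $0$. Suppose that a non-zero polynomial $R\in\C[W_1,\ldots,W_n]$ of degree at most $\delta$ vanishes on $S[n]$. There exists a subspace $V$ of $\Q^n$, of dimension $d<n$, such that $S$ is covered by at most $\delta^{n-d}$ translates of $V$.
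\end{lemma}

\begin{proof}
For $i=0,\ldots,n$, let
\[
Z_i=\{x\in\C^n\mid R(x+s)=0\text{ for all }s\in S[i]\}.
\]
Then $Z_0\supseteq\cdots\supseteq Z_n\ni0$ and $\dim Z_0\leq n-1$. So there is an $i<n$ such that $Z_i$ and $Z_{i+1}$ have the same dimension $d_0$. Let $Z$ be an irreducible component of $Z_{i+1}$ of this dimension. For each $s\in S$, the translate $Z+s$ is contained in $Z_i$, and is therefore a component of $Z_i$. By the remark following Theorem \ref{thm:bezout}, there are at most $\delta^{n-d_0}$ different such translates.

The stabiliser $V_\C=\{v\in\C^n\mid Z+v=Z\}$ is a Zariski closed subgroup of $\C^n$. It is therefore a linear subspace, and its dimension is at most $d_0$. We have shown that $S$ meets at most $\delta^{n-d_0}$ cosets of $V_\C$. The subspace $V=V_\C\cap\Q^n$ has dimension $d\leq d_0<n$, and has the required property.
\end{proof}

To include the multiplicative coordinate we use the device of the zero lemma in \cite{LMN}. It rests on Descartes' rule of signs, which is insensitive to the coefficients involved.

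\begin{lemma}\label{lem:zero}
Let $n,a,b$ be positive integers. Let $\Sigma\subseteq\Q^n\times\Q_{>0}$ be a finite set which contains the identity and on which the last coordinate takes at least $a$ values. Suppose that $\Sigma[n+1]$ lies in the zero set of a non-zero polynomial $P\in\R[W_1,\ldots,W_n,Y]$, of total degree at most $b$ in $W$ and degree less than $a$ in $Y$. There exists a subspace $V$ of $\Q^n$, of dimension $d<n$, such that the projection $S$ of $\Sigma$ to $\Q^n$ is covered by at most $(ab)^{n-d}$ translates of $V$.
\end{lemma}

\begin{proof}
Write $P=\sum_{j=1}^rQ_j(W)Y^{l_j}$, where $r\leq a$, the $l_j$ are distinct and the $Q_j$ are non-zero. Choose $\langle u_i,v_i\rangle\in\Sigma$, for $i=1,\ldots,r$, with the $v_i$ distinct, and set
\[
R(W)=\det\big(Q_j(W+u_i)\,v_i^{l_j}\big)_{1\leq i,j\leq r}.
\]
This polynomial has degree at most $\sum_j\deg Q_j\leq ab$. Its homogeneous part of degree $\sum_j\deg Q_j$ is $\det(v_i^{l_j})$ times the product of the leading forms of the $Q_j$. A non-zero real polynomial with at most $r$ terms has fewer than $r$ positive roots, so $\det(v_i^{l_j})\neq0$. Hence $R\neq0$.

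If $\langle w,y\rangle\in\Sigma[n]$, then $P(w+u_i,yv_i)=0$ for every $i$. This says that the non-zero vector $(y^{l_j})_j$ lies in the kernel of the matrix defining $R(w)$. So $R$ vanishes on $S[n]$, and we conclude by Lemma \ref{lem:additive}.
\end{proof}

\section{Uniform counting near exponential hypersurfaces}
\label{sec:counting}

We first show that the points near a restricted piece of the hypersurface lie on a single algebraic hypersurface. Its degrees are chosen before the linear form is given.

\begin{proposition}\label{prop:interp}
Let $\langle n,A,B,U\rangle$ be admissible. There exist positive integers $a\leq U$ and $b$, with $ab\leq U^2$, which have the following property. Let $\tau\colon\R^n\to\R$ be any linear form, and let $Z$ be the set of $\langle w,y\rangle\in\Q^n\times\Q_{>0}$ such that
\begin{equation}\label{eq:Z}
h(w)\leq4nA,\quad h(y)\leq4nB,\quad|\tau(w)|\leq3n,\quad|\log y-\tau(w)|\leq4ne^{-U}.
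\end{equation}
Then $Z$ lies in the zero set of a non-zero polynomial $P\in\Q[W_1,\ldots,W_n,Y]$, of total degree at most $b$ in $W$ and degree less than $a$ in $Y$.
\end{proposition}

\begin{proof}
Put $L=\log U$ and
\[
t=\left\lceil\frac{200nA}{L}\right\rceil,\qquad a=4nt,\qquad b=\left\lfloor\frac{U}{tL}\right\rfloor,\qquad m=bt.
\]
Since $L\leq A$, we have $200nA\leq tL\leq201nA\leq201U^{1/3}$. Taking $U_0$ sufficiently large, as we do throughout the proof, we obtain
\begin{equation}\label{eq:params}
b\geq\frac{U^{2/3}}{202},\qquad\frac U2\leq mL\leq U,\qquad na\leq804U^{1/3},\qquad ab\leq\frac{4nU}{L}\leq U^2.
\end{equation}
We also have $4nAb\leq U/50$ and $4nBa\leq3216n^3AB/L\leq0.033U$, so that
\begin{equation}\label{eq:cost}
4nAb+4nBa\leq0.053U.
\end{equation}

There are $D=a\binom{b+n}{n}$ monomials $W^\kappa Y^l$ with $|\kappa|\leq b$ and $0\leq l<a$. Suppose that there is no polynomial $P$ as in the statement. Then there are $D$ points of $Z$ at which the matrix of values of these monomials is non-singular. Index the rows by the points. Multiply the row of $\langle w,y\rangle$ by $q^bs^a$, where $q$ and $s$ are the denominators of $w$ and $y$. The result is a non-singular integer matrix $\mathcal M$ with entries $q^bs^aw^\kappa y^l$. By \eqref{eq:cost}, we have $|q^bs^aw^\kappa|\leq e^{0.053U}$.

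Let $E(x)=\sum_{j<m}x^j/j!$. Write $\mathcal M=\mathcal M_1+\mathcal M_2$, where $\mathcal M_1$ has entries $q^bs^aw^\kappa E(l\tau(w))$. We shall show that $\mathcal M_1$ has low rank and that $\mathcal M_2$ is small.

Choose linear coordinates $Z_1,\ldots,Z_n$ on $\R^n$ such that $\tau$ is a multiple of $Z_1$. Each polynomial $W^\kappa E(l\tau(W))$ has degree less than $b+m\leq2m$ in $Z_1$, and total degree at most $b$ in $Z_2,\ldots,Z_n$. These polynomials therefore span a space of dimension at most $2m\binom{b+n-1}{n-1}$. On the other hand,
\[
D=a\,\frac{b+n}{n}\binom{b+n-1}{n-1}\geq4m\binom{b+n-1}{n-1}.
\]
So $\mathcal M_1$ has rank at most $D/2$.

Now let $x=l\tau(w)$, so that $|x|\leq3na$ and $|E(x)|\leq e^{3na}$. By \eqref{eq:params} and the bound $n\leq U^{1/9}$, we have $3e\,na/m=12e\,n^2/b\leq U^{-1/4}$. Hence
\[
|e^x-E(x)|\leq e^{3na}\left(\frac{3e\,na}{m}\right)^m\leq e^{3na}e^{-mL/4}\leq e^{3na}e^{-U/8}.
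\]
The last condition in \eqref{eq:Z} gives
\[
|y^l-e^x|\leq e^{3na}\cdot8na\,e^{-U}\leq e^{3na}e^{-U/8}.
\]
Thus, with $\Theta=e^{0.053U+3na}$, the entries of $\mathcal M_1$ are at most $\Theta$ in absolute value, and those of $\mathcal M_2$ are at most $2e^{-U/8}\Theta$.

Expand $\det\mathcal M$ by linearity in the rows as a sum of $2^D$ determinants. Any of these with more than $D/2$ rows taken from $\mathcal M_1$ is zero. Therefore
\[
1\leq|\det\mathcal M|\leq2^DD!\,\Theta^D\big(2e^{-U/8}\big)^{D/2}\leq\big(3D\Theta e^{-U/16}\big)^D.
\]
But $D\leq a(b+1)^n$, and so $\log(3D\Theta)\leq0.053U+O(U^{1/3})<U/16$. This is a contradiction.
\end{proof}

We can now count in the restricted setting, where $\log y$ is confined to an interval of length one. The bound depends neither on the interval nor on $\lambda$.

\begin{theorem}\label{thm:res}
Let $\langle n,A,B,U\rangle$ be admissible, let $\lambda\colon\R^n\to\R$ be affine and let $u$ be a real number. There are at most $U^{2n}$ elements $y$ of $Y(\lambda;A,B,U)$ such that $u\leq\log y\leq u+1$.
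\end{theorem}

\begin{proof}
We use induction on $n$, keeping $A,B,U$ fixed. The statement also makes sense in dimension zero, where $\lambda$ is a constant. There it holds by Lemma \ref{lem:heights}(ii), since $2e^{-U}<e^{-2B}$.

Let $n\geq1$, and let $a,b$ be given by Proposition \ref{prop:interp}. Choose $\Sigma_0\subseteq X(\lambda;A,B,U)$ containing exactly one point for each of the values of $y$ to be counted. We may suppose that $\#\Sigma_0\geq a$, as $a\leq U$. Fix $\langle w_0,y_0\rangle\in\Sigma_0$ and put
\[
\Sigma=\{\langle w-w_0,y/y_0\rangle\mid\langle w,y\rangle\in\Sigma_0\},\qquad\tau=\lambda-\lambda(0).
\]
By Lemma \ref{lem:heights}, each point $\langle w,y\rangle$ of $\Sigma[n+1]$ satisfies
\[
h(w)\leq(n+2)A+\log(2n+2),\qquad h(y)\leq2(n+1)B.
\]
It also satisfies $|\log y|\leq n+1$ and $|\log y-\tau(w)|\leq2(n+1)e^{-U}$. These inequalities imply \eqref{eq:Z}. We may therefore apply Proposition \ref{prop:interp} and then Lemma \ref{lem:zero}. We find that the projection of $\Sigma_0$ to $\Q^n$ is covered by at most $U^{2(n-d)}$ translates of a subspace of $\Q^n$ of some dimension $d<n$.

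Let $V'$ be one of these translates. There are $d$ coordinates such that the projection $\pi$ to these coordinates is a bijection from $V'$ to $\Q^d$. The inverse of this bijection extends to an affine map $\sigma\colon\R^d\to\R^n$. If $\langle w,y\rangle\in\Sigma_0$ and $w\in V'$, then
\[
\langle\pi(w),y\rangle\in X(\lambda\circ\sigma;A,B,U),
\]
by Lemma \ref{lem:heights}(iii). We know nothing about the coefficients of $\lambda\circ\sigma$, but the inductive hypothesis holds for every affine function. It shows that there are at most $U^{2d}$ such points. Summing over the translates gives $\#\Sigma_0\leq U^{2n}$.
\end{proof}

Once the height is fixed, only a bounded range of values of $\log y$ is relevant. So the uniformity of the last result gives the unrestricted statement.

\begin{theorem}\label{thm:unres}
Let $\langle n,A,B,U\rangle$ be admissible. For every affine function $\lambda\colon\R^n\to\R$, we have
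\[
\#Y(\lambda;A,B,U)\leq U^{3n}.
\]
\end{theorem}

\begin{proof}
Each $y$ in this set has $|\log y|\leq B$. Cover $[-B,B]$ by at most $2B+1\leq U$ intervals of length one, and apply Theorem \ref{thm:res} to each of them.
\end{proof}

\section{Perfect powers in short intervals}
\label{sec:intervals}

In this section we use Theorem \ref{thm:unres} with $n=1$. For real numbers $N>1$ and $K\geq2$, let $\mathcal P(N,K)$ be the set of primes $k$ such that $[N,N+N^{1-1/K}]$ contains the $k$th power of a positive integer. We write
\[
T=\log N,\qquad\ell=\log T,\qquad U=T/K.
\]
We begin by bounding the number of exponents in a given range.

\begin{lemma}\label{lem:range}
Let $j$ be a positive integer, let $1\leq M\leq M'$, and put $A=\max\{\log U,\,j\log M'\}$. Suppose that $U\geq U_0$, that $A\leq U^{1/3}$ and that
\[
M\geq2\cdot10^5\,\frac{jKA}{\log U}.
\]
Then $\mathcal P(N,K)$ has at most $jU^{3/j}$ elements in $[M,M']$.
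\end{lemma}

\begin{proof}
Let $s$ be the number of these elements; we may suppose that $s\geq j$. For each such $k$, choose $x_k$ with $x_k^k$ in the interval. Then $0\leq k\log x_k-T\leq e^{-U}$. Given a set $I$ of $j$ of these primes, put
\[
w_I=\sum_{k\in I}\frac1k,\qquad y_I=\prod_{k\in I}x_k.
\]
Let $B=2jT/M$ and $\lambda(w)=Tw$. The hypotheses say that $\langle1,A,B,U\rangle$ is admissible, and they imply that $j\leq M$. So $0<w_I\leq1$. The denominator of $w_I$ is exactly $\prod_{k\in I}k$, which gives $h(w_I)\leq A$. We also have
\[
h(y_I)\leq\frac{j(T+1)}{M}\leq B,\qquad|\log y_I-Tw_I|\leq\frac jMe^{-U}\leq e^{-U}.
\]
Thus $y_I\in Y(\lambda;A,B,U)$.

If $I\neq I'$, then $w_I$ and $w_{I'}$ have different denominators, and so $|Tw_I-Tw_{I'}|\geq e^{-2A}>2e^{-U}$. Hence $y_I\neq y_{I'}$. Theorem \ref{thm:unres} now gives $(s/j)^j\leq\binom sj\leq U^3$.
\end{proof}

Two applications of this lemma account for all but the smallest exponents.

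\begin{theorem}\label{thm:exponents}
Let $0<\epsilon<1$, and let $N$ be sufficiently large in terms of $\epsilon$. Suppose that $2\leq K\leq(\log N)^{1-\epsilon}$. Then
\[
\#\mathcal P(N,K)\ll\frac{K\log\log N}{\epsilon(\log K)^2}.
\]
\end{theorem}

\begin{proof}
We have $\epsilon\ell\leq\log U\leq\ell$ and $\log K\leq\ell$. Every $k\in\mathcal P(N,K)$ satisfies $k\leq(T+1)/\log2\leq2T$. Let $j=\lceil6\ell/\log K\rceil$, so that
\[
j\leq\frac{7\ell}{\log K}\leq11\ell,\qquad U^{3/j}\leq\sqrt K.
\]
Set
\[
M_0=\frac{3\cdot10^7K\ell\log(K\ell)}{\epsilon(\log K)^2},\qquad M_1=K\ell^3.
\]
We apply Lemma \ref{lem:range} to the ranges $[M_0,M_1]$ and $[M_1,2T]$, omitting either if it is empty. In both cases $A\ll\ell^2$, so the conditions $U\geq U_0$ and $A\leq U^{1/3}$ hold for large $N$.

For the first range we have $A\leq21\ell\log(K\ell)/\log K$. Hence
\[
2\cdot10^5\,\frac{jKA}{\log U}\leq\frac{2\cdot10^5\cdot7\cdot21\cdot K\ell\log(K\ell)}{\epsilon(\log K)^2}\leq M_0.
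\]
For the second we have $A\leq2j\ell$. Hence, for large $N$,
\[
2\cdot10^5\,\frac{jKA}{\log U}\leq\frac{4\cdot10^5Kj^2}{\epsilon}\leq M_1.
\]
Since $\log K\leq\sqrt K$, the two ranges together contain at most $2j\sqrt K\leq14K\ell/(\log K)^2$ elements of $\mathcal P(N,K)$.

Finally, $M_0\geq K\ell/\log K\geq\sqrt{K\ell}$. By Chebyshev's estimate, the number of primes below $M_0$ is
\[
\ll\frac{M_0}{\log(K\ell)}\ll\frac{K\ell}{\epsilon(\log K)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introintervals}]
We may suppose that $N$ is sufficiently large. Every perfect power is a $k$th power for some prime $k$. If $x^k\geq N$, then $(x+1)^k-x^k\geq2x^{k-1}\geq2\sqrt N$, so the interval contains at most one $k$th power for each $k$. Now apply Theorem \ref{thm:exponents} with $K=2$ and $\epsilon=1/2$.
\end{proof}

For longer intervals, Theorem \ref{thm:exponents} is best possible.

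\begin{corr}\label{cor:sharp}
Let $0<\epsilon<1/2$, and let $N$ be sufficiently large in terms of $\epsilon$. Suppose that $(\log N)^\epsilon\leq K\leq(\log N)^{1-\epsilon}$. Then
\[
\frac K{\log K}\ll\#\mathcal P(N,K)\ll_\epsilon\frac K{\log K}.
\]
\end{corr}

\begin{proof}
The upper bound follows from Theorem \ref{thm:exponents}, as $\ell\leq\epsilon^{-1}\log K$. For the lower bound, let $k\leq K/2$ be prime and put $\xi=N^{1/k}\geq e^{2U}$. For large $N$ we have $K\leq e^U$, so $2k/\xi\leq e^{-U}$. Then
\[
N\leq\lceil\xi\rceil^k\leq Ne^{k/\xi}\leq N(1+2k/\xi)\leq N+N^{1-1/K}.
\]
So $\mathcal P(N,K)$ contains every prime up to $K/2$.
\end{proof}

\begin{remark}
Let $N=2^P$, where $P$ is the product of the first $s$ primes. Then $\#\mathcal P(N,2)\geq s\gg\log\log N/\log\log\log N$. So, as a bound on the number of exponents, the case $K=2$ of Theorem \ref{thm:exponents} is within a factor $\log\log\log N$ of the truth.
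\end{remark}

\section{Shifted products which are powers}
\label{sec:products}

We first work with integers in a range $(e^T,e^{5T/4}]$, where $T$ is sufficiently large. For $a,b$ in this range we have $e^{2T}<ab+1\leq e^{3T}$. Throughout the section we put
\[
\ell=\log T,\qquad r=\lceil130\ell\rceil,\qquad J=\lceil5r\ell\rceil,\qquad M=6\cdot10^5\,r^3J^2,
\]
so that $M\ll\ell^7$. By the \emph{rank} of a set of positive integers we mean the rank of the multiplicative group which it generates.

The counting theorem shows that shifted products with large exponents have small rank.

\begin{lemma}\label{lem:rankupper}
Let $a_1,\ldots,a_r$ be integers in $(e^T,e^{5T/4}]$. The set of those numbers $a_ia_j+1$, with $i<j$, which are $k$th powers for some $k\geq M$ has rank less than $J$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a set $F$ of $J$ pairs $f=\{i,j\}$ for which the numbers $a_ia_j+1=x_f^{k_f}$ are multiplicatively independent, with $k_f\geq M$. We have $\log x_f\leq3T/M$ and $k_f\leq3T/\log2\leq5T$.

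Let $\mathbf e_1,\ldots,\mathbf e_r$ be the standard basis of $\Q^r$, and put $w_f=(\mathbf e_i+\mathbf e_j)/k_f$. Define $\lambda(w)=\sum_iw_i\log a_i$. Then
\[
|\log x_f-\lambda(w_f)|=\frac1{k_f}\log\left(1+\frac1{a_ia_j}\right)\leq\frac{e^{-2T}}{M}.
\]
For $I\subseteq F$, let $w_I=\sum_{f\in I}w_f$ and $y_I=\prod_{f\in I}x_f$. As $J\leq M$, the coordinates of $w_I$ lie in $[0,1]$, and its denominator is at most $(5T)^J$. It follows that
\[
y_I\in Y(\lambda;A,B,T),\qquad\text{where }A=2J\ell\text{ and }B=3JT/M.
\]
By the choice of $M$, we have $r^3AB=10^{-5}T\log T$. Also $r^3A\ll\ell^6$. So $\langle r,A,B,T\rangle$ is admissible.

The $2^J$ numbers $y_I$ are distinct, by independence. Theorem \ref{thm:unres} gives $2^J\leq T^{3r}$, that is, $J\leq3r\ell/\log2<5r\ell$. This is a contradiction.
\end{proof}

In the other direction, the shifted products of $r$ elements chosen at random from a much larger set have rank of order $r^2$. This has nothing to do with their being powers. The first step of the proof is the counting argument behind Gallagher's larger sieve \cite{Gal}.

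\begin{lemma}\label{lem:sieve}
Let $S$ be a set of $m\geq400r^2$ integers in $(e^T,e^{5T/4}]$. Suppose that $\cE\subseteq S^2$ has at least $0.95m^2$ elements. There exist $a_1,\ldots,a_r\in S$, not necessarily distinct, such that the set
\[
\mathcal N=\{a_ia_j+1\mid i<j\text{ and }\langle a_i,a_j\rangle\in\cE\}
\]
has rank at least $r(r-1)/24$.
\end{lemma}

\begin{proof}
Below, $q$ ranges over prime powers and $\Lambda$ is the von Mangoldt function. Let $C_q$ be the number of $\langle a,a'\rangle\in S^2$ with $a\neq a'$ and $q\mid a-a'$. Let $E_q$ be the number of $\langle a,b\rangle\in S^2$ with $q\mid ab+1$. Then
\begin{equation}\label{eq:collisions}
\sum_q\Lambda(q)C_q=\sum_{a\neq a'}\log|a-a'|\leq\tfrac54m^2T.
\end{equation}
Write $m_u$ for the number of elements of $S$ in the residue class $u$ modulo $q$. The map $u\mapsto-u^{-1}$ permutes the invertible classes. By the Cauchy--Schwarz inequality,
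\[
E_q=\sum_{u\text{ invertible}}m_um_{-u^{-1}}\leq\sum_um_u^2=C_q+m.
\]

Call $q$ \emph{rare} if $C_q<10m$. If $q$ is not rare, then $E_q\leq1.1C_q$. By \eqref{eq:collisions}, the sum of $\Lambda(q)E_q$ over such $q$ is at most $1.375m^2T$. However, the sum of $\log(ab+1)$ over $\cE$ is at least $1.9m^2T$. Therefore
\begin{equation}\label{eq:rare}
\sum_{\langle a,b\rangle\in\cE}\ \sum_{\substack{q\mid ab+1\\q\text{ rare}}}\Lambda(q)\geq\tfrac12m^2T.
\end{equation}
If $q$ is rare, then $E_q<11m$, and every $m_u$ is at most $4\sqrt m$. In particular, for each $a$ there are at most $4\sqrt m$ elements $b\in S$ with $q\mid ab+1$.

Now choose $a_1,\ldots,a_r$ independently and uniformly at random from $S$. Fix $i<j$ and a rare $q$, and condition on the values of $a_i$ and $a_j$. The probability that $q$ divides $a_{i'}a_{j'}+1$ for some other pair $i'<j'$ is at most
\[
2r\cdot\frac4{\sqrt m}+\frac{r^2}2\cdot\frac{11}m<\frac12.
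\]
Here the first term accounts for the pairs which meet $\{i,j\}$, and the second for those which do not.

Let $\Xi_{i,j}$ be zero if $\langle a_i,a_j\rangle\notin\cE$. Otherwise, let it be the sum of $\Lambda(q)$ over the rare $q$ which divide $a_ia_j+1$ and do not divide $a_{i'}a_{j'}+1$ for any other pair $i'<j'$. By \eqref{eq:rare} and the last estimate, the expectation of $\Xi_{i,j}$ is at least $T/4$. No $q$ contributes to two of these sums, and every $q$ which contributes divides an element of $\mathcal N$. So there is a choice of $a_1,\ldots,a_r$ for which
\begin{equation}\label{eq:lcm}
\log\operatorname{lcm}\mathcal N\geq\sum_{i<j}\Xi_{i,j}\geq\frac{r(r-1)}8\,T.
\end{equation}

Let $\rho$ be the rank of $\mathcal N$ for this choice. The vectors of $p$-adic valuations $v(\nu)=(v_p(\nu))_p$, for $\nu\in\mathcal N$, span a real vector space of dimension $\rho$. Choose $\nu_1,\ldots,\nu_\rho\in\mathcal N$ whose vectors have the largest absolute determinant with respect to a fixed basis of this space. By Cramer's rule, each $v(\nu)$ is a linear combination of $v(\nu_1),\ldots,v(\nu_\rho)$ with coefficients in $[-1,1]$. These vectors have non-negative entries, so each $\nu\in\mathcal N$ divides $\nu_1\cdots\nu_\rho$. Hence $\log\operatorname{lcm}\mathcal N\leq3\rho T$. Comparing this with \eqref{eq:lcm} proves the lemma.
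\end{proof}

It remains to show that few pairs have a small exponent. Here we follow earlier work on the problem \cite{BG,DEGS}, and the argument for odd exponents is Gyarmati's gap principle \cite{Gya}.

\begin{lemma}\label{lem:smallexp}
Let $\cS$ be a non-empty set of integers in $(e^T,e^{5T/4}]$. There exists $S\subseteq\cS$, of cardinality $m\geq10^{-8}\,\#\cS$, with the following properties.
\begin{enumerate}[(i)]
\item There are at most $m^2/100$ pairs $\langle a,b\rangle\in S^2$ with $a\neq b$ and $ab+1$ a square.
\item For each $k\geq3$, there are at most $2m^{3/2}$ pairs $\langle a,b\rangle\in S^2$ with $a\neq b$ and $ab+1$ a $k$th power.
\end{enumerate}
\end{lemma}

\begin{proof}
Join distinct $a,b\in\cS$ by an edge if $ab+1$ is a square, and let $S_0=\cS$. If some vertex of $S_i$ has more than $\#S_i/100$ neighbours in $S_i$, let $S_{i+1}$ be the set of these neighbours. If $S_5$ were defined, then any one of its elements, together with the five vertices used, would contradict Theorem \ref{thm:dujella}. So the process stops at some $S=S_i$ with $i\leq4$. This set has the required size and satisfies (i).

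For (ii), suppose that $a<b$ and $c<d$ are in $S$ and that $ac+1$, $ad+1$, $bc+1$ and $bd+1$ are all $k$th powers. Write $(ac+1)(bd+1)=u^k$ and $(ad+1)(bc+1)=v^k$. Then
\[
0<u^k-v^k=(b-a)(d-c)<e^{5T/2}.
\]
But $u>v$ and $v^k>e^{4T}$, so $u^k-v^k\geq v^{k-1}>e^{8T/3}$. This is impossible.

Thus, in the graph on $S$ defined by $k$th powers, two vertices have at most one common neighbour. By convexity, the average degree $\delta$ of this graph satisfies $\delta(\delta-1)\leq m-1$. So $\delta\leq2\sqrt m$, which proves (ii).
\end{proof}

We combine the three lemmas to obtain a bound for a single range.

\begin{theorem}\label{thm:onescale}
Let $T$ be sufficiently large. Suppose that $\cS$ is a set of integers in $(e^T,e^{5T/4}]$ and that $ab+1$ is a perfect power for all distinct $a,b\in\cS$. Then $\#\cS\ll(\log T)^{14}$.
\end{theorem}

\begin{proof}
We may suppose that $\cS$ is non-empty. Take $S$ and $m$ as in Lemma \ref{lem:smallexp}. As $M\ll\ell^7$, it is enough to show that $m<(200M)^2$.

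Suppose otherwise, and let $\cE$ be the set of $\langle a,b\rangle\in S^2$ for which $ab+1$ is a $k$th power for some $k\geq M$. Any other pair either has $a=b$, or gives a square, or gives a $k$th power with $3\leq k<M$. The number of these other pairs is therefore at most
\[
m+\frac{m^2}{100}+2Mm^{3/2}\leq\frac{3m^2}{100}.
\]
We also have $m\geq400r^2$. So Lemma \ref{lem:sieve} provides $a_1,\ldots,a_r$ for which the corresponding set $\mathcal N$ has rank at least $r(r-1)/24$. For large $T$ we have $r(r-1)/24\geq5.4\,r\ell\geq J$. This contradicts Lemma \ref{lem:rankupper}.
\end{proof}

Finally, covering $\{1,\ldots,N\}$ by such ranges gives our main application.

\begin{proof}[Proof of Theorem \ref{thm:introproducts}]
Fix an absolute constant $T_0\geq3$ such that Theorem \ref{thm:onescale} holds for all $T\geq T_0$, and put $T_i=(5/4)^iT_0$. The set $\cS$ has $O(1)$ elements which are at most $e^{T_0}$. Each of its other elements lies in a range $(e^{T_i},e^{T_{i+1}}]$ with $T_i\leq\log N$. There are $O(\log\log N)$ such ranges, and each contains $O((\log\log N)^{14})$ elements of $\cS$.
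\end{proof}

\end{document}
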